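\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newenvironment{proofclaim}{\noindent{\em Proof.}}{\hfill$\diamond$\medskip}
\newcommand{\Oh}{{\cal O}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\maj}{\operatorname{maj}}
\newcommand{\cost}{\operatorname{cost}}

\title{The use of well-linked sets for linear-time {\sc Maximum Matching} on graphs of bounded clique-width and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the following question: on which graph classes can {\sc Maximum Matching} be solved in linear time, when nothing but the graph is given?
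Ducoffe and Popa obtained an $\Oh(k^4 n+m\log n)$-time algorithm for the graphs whose prime quotient subgraphs, in the modular decomposition, can be pruned down to at most $k$ vertices.
Our main result only requires these pruned subgraphs to have {\em clique-width} at most $k$.
It computes a maximum matching deterministically in $\Oh(n+m)+f(k)$ time, where $f$ is computable and the constant in $\Oh(\cdot)$ does not depend on $k$.
In particular, the problem is solvable in linear time on every class of bounded clique-width, with no clique-width expression in the input.
The best previous bounds for these classes were almost linear.
Under the original hypothesis of Ducoffe and Popa, we also improve their bound to $\Oh(k^2\log k\cdot n+m)$.

Our main technical step is an algorithm that, in $\Oh(n+m)+f(k)$ time, finds a rank decomposition of width at most $6k$ or reports that the rank-width exceeds $k$.
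To our knowledge, this is the first linear-time approximation algorithm for rank-width, for every fixed $k$.
\end{abstract}

\section{Introduction}\label{sec:intro}

{\em How much structure must a graph have for a maximum matching to be computable in linear time?}
On general graphs, the $\Oh(m\sqrt n)$ bound of Micali and Vazirani~\cite{MV80} stood for decades on sparse inputs.
Two recent preprints give randomized algorithms that run in $n^{2+o(1)}$ time~\cite{LLZ26} and in $(n+m)^{1+o(1)}$ time~\cite{OAI26}.
So, what a structural hypothesis can still offer is a deterministic algorithm whose running time is exactly linear, including the time spent in finding the structure.
We obtain such an algorithm for a common generalization of two hypotheses from the literature, one based on {\em modules} and the other on {\em clique-width}.
We first review them, then we describe our results.

\subsection{Related work}

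\paragraph{\sc Modular Decomposition.}
Coudert, Ducoffe and Popa~\cite{CDP19} solved {\sc Maximum Matching} in $\Oh(k^4n+m)$ time when all prime quotient subgraphs in the modular decomposition have order at most $k$.
Kratsch and Nelles~\cite{KN18} improved this to $\Oh(k^2\log k\cdot n+m)$.
Ducoffe and Popa~\cite{DP18} weakened the hypothesis: they first {\em prune} every quotient subgraph, by deleting its pendant, anti-pendant, twin, universal and isolated vertices as long as possible.
If at most $k$ vertices remain in each, then their algorithm runs in $\Oh(k^4n+m\log n)$ time.
They asked about quotient subgraphs of bounded treewidth.
They also gave a quasi linear-time algorithm for bounded split-width~\cite{DP18b}.

\paragraph{\sc Clique-width.}
Bounded treewidth, modular-width, split-width and modular treewidth all imply bounded clique-width.
For treewidth $k$, an $\Oh(k^2n\log n)$-time algorithm is known~\cite{IOO18}.
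For bounded clique-width, Ducoffe~\cite{Duc22} gave an almost linear-time algorithm, based on the Tutte--Berge formula and on a recursive dissection.
It needs a clique-width expression as part of the input.

Finding such an expression is a second obstacle.
The usual way goes through the rank-width of Oum and Seymour~\cite{OS06}.
After a long series of improvements, the best bounds for fixed $k$ are the $\Oh_k(n^2)$ of Fomin and Korhonen~\cite{FK22} and the $\Oh_k(n\cdot 2^{\sqrt{\log n}\log\log n})+\Oh(m)$ of Korhonen and Soko{\l}owski~\cite{KS24}.
Both compute the rank-width exactly, but we know of no faster approximation.
For treewidth the situation is better.
Bodlaender's algorithm~\cite{Bod96} is linear for fixed $k$, and Korhonen, Lokshtanov and Saurabh~\cite{KLS26} recently proved Courcelle's theorem with a running time of the form $\Oh(n+m)+f(k)$.
Such bounds are called {\em truly linear}.

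\subsection{Our contributions}

We prove that if the pruned subgraph of every prime quotient subgraph has clique-width at most $k$, then a maximum matching can be computed deterministically in $\Oh(n+m)+f(k)$ time (Theorem~\ref{thm:main}).
The algorithm is given neither $k$ nor a decomposition.
This hypothesis holds for the graphs of~\cite{DP18}, which can have unbounded clique-width, and for all graphs of clique-width at most $k$.
For each fixed $k$ the running time is optimal.
Our function $f$ is a tower of exponentials, and we do not obtain a polynomial dependence on the clique-width.
Under the hypothesis of~\cite{DP18} we do keep a polynomial dependence, with the better bound $\Oh(k^2\log k\cdot n+m)$.

The proof has three ingredients.
The first is a truly linear $6$-approximation of rank-width (Theorem~\ref{thm:decomposition}).
It repeatedly contracts small well-linked sets.
In order to find them, we group the vertices with nearly equal neighbourhoods, and we show that the differences within the groups form a graph of bounded treewidth.
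The second is a description, by a bounded number of inequalities and parity conditions, of the ways in which a subgraph can leave vertices exposed.
With it, each node of the decomposition is handled in a number of steps that depends only on $k$.
The third is a linear-time implementation of the pruning process.

Several ideas come from earlier work.
Our arguments on well-linked sets follow Robertson and Seymour~\cite{RS91} and Oum and Seymour~\cite{OS06}; hierarchies of such sets were used for treewidth by Korhonen~\cite{Kor25}.
Near-twins are found by random sampling in~\cite{DK26}, and in expected linear time in~\cite{BDPST26}; we use a deterministic greedy rule.
Gurski and Wanke~\cite{GW00} showed that bounded clique-width implies bounded treewidth in the absence of large bicliques, which is the idea behind Claim~\ref{claim:tw}.
The use of Tutte's condition for bounded clique-width is due to Ducoffe~\cite{Duc22}, and the sets that we describe are jump systems in the sense of~\cite{BC95}.
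The matching rules for pruned vertices are those of~\cite{DP18}, used as a black box.

\bigskip
Section~\ref{sec:prelim} contains the definitions and the results that we quote.
The decomposition algorithm is in Section~\ref{sec:decomposition}.
Matchings are computed in Section~\ref{sec:matching}, which ends with our main result (Section~\ref{sec:main}).
We give applications in Section~\ref{sec:applications} and open problems in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and they are given by adjacency lists.
The input graph $G=(V,E)$ has $n$ vertices and $m$ edges.
For $X\subseteq V$, we write $N(X)$ for the set of neighbours of $X$ outside $X$, and $\vol(X)$ for the sum of the degrees in $X$.
We work on a word RAM with words of $\Theta(\log n)$ bits.
{\em All constants hidden by $\Oh(\cdot)$ are absolute.}

\subsection*{Rank-width}

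Let $A$ be the adjacency matrix of $G$ over $\mathrm{GF}(2)$.
The {\em cut-rank} of $X\subseteq V$ is $\rho(X)=\rk A[X,V\setminus X]$.
It is symmetric and submodular~\cite{OS06}, and so
\begin{align}
\rho(X\cap Y)+\rho(X\cup Y)&\le\rho(X)+\rho(Y),\label{eq:sub}\\
\rho(X\setminus Y)+\rho(Y\setminus X)&\le\rho(X)+\rho(Y).\label{eq:pos}
\end{align}
Two vertices of $X$ are in the same {\em class} of $X$ if they have the same neighbours outside $X$.
There are at most $2^{\rho(X)}$ classes.

A {\em layout} of a family of disjoint vertex sets, called {\em parts}, is a rooted tree whose leaves are the parts and whose internal nodes have two children.
We denote by $V_t$ the union of the parts below the node $t$.
The {\em width} of the layout is $\max_t\rho(V_t)$.
A layout of $G$, or rank decomposition, is a layout of the singletons of $V$, and the {\em rank-width} of $G$ is the least width of such a layout.
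It does not increase when taking induced subgraphs.
It is at most the clique-width~\cite{OS06}, and at most the treewidth plus one~\cite{Oum08}.
Our algorithms use clique-width only through the first inequality.

If $t_1,t_2$ are the children of $t$, then every class of $V_{t_1}$ or $V_{t_2}$ lies in one class of $V_t$.
Moreover, a class of $V_{t_1}$ and a class of $V_{t_2}$ are joined by all possible edges or by none.
A layout is {\em annotated} if the classes of every $V_t$ are numbered, and these two relations are stored as tables at every internal node.

\begin{lemma}\label{lem:cut}
Let $T$ be a layout of width at most $w$ of a partition ${\cal P}$ of $V$, and let $\emptyset\ne{\cal B}\subseteq{\cal P}$.
Then ${\cal P}\setminus{\cal B}$ can be divided into at most $2|{\cal B}|$ groups, the union of each having cut-rank at most $2w$.
\end{lemma}

\begin{proof}
Let $T'$ be the union of the paths from the root to the leaves in ${\cal B}$.
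Call a node of $T'$ special if it has zero or two children in $T'$.
There are $2|{\cal B}|-1$ special nodes.
For a special node $t$, let $\hat t$ be its highest ancestor, possibly $t$ itself, such that $t$ is the only special node on the path from $\hat t$ to $t$.
These paths partition $T'$.
The lowest ancestor in $T'$ of a leaf outside ${\cal B}$ is not special, so this leaf lies in exactly one set $V_{\hat t}\setminus V_t$.
These sets avoid the parts in ${\cal B}$, and they have cut-rank at most $2w$ by~\eqref{eq:pos}.
\end{proof}

The {\em trace} of a vertex $u$ on a set $S$ is $N(u)\cap S$.
The next bound is well known.

\begin{lemma}\label{lem:traces}
If $G$ has rank-width at most $k$ and $\emptyset\neq S\subseteq V$, then the vertices of $G$ have at most $3\cdot4^k|S|$ distinct traces on $S$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cut}, $V\setminus S$ is the union of at most $2|S|$ sets with at most $4^k$ classes each.
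Each class gives one trace, and the vertices of $S$ give at most $|S|$ more.
\end{proof}

\subsection*{Modular decomposition}

A {\em module} is a vertex set with at most one class.
The modular decomposition of $G$ recursively partitions $V$ into modules, so that each {\em quotient subgraph}, obtained by keeping one vertex per module, is edgeless, complete or prime (that is, with only trivial modules).
Prime quotient subgraphs are connected.
All the quotient subgraphs have $\Oh(n)$ vertices in total, and they can be computed in $\Oh(n+m)$ time~\cite{MS99}.

A vertex of a $p$-vertex graph is a {\em one-vertex extension} if its degree is $0$, $1$, $p-2$ or $p-1$, or if it has a twin, that is, another vertex with the same open or the same closed neighbourhood.
A {\em pruning sequence} deletes one-vertex extensions of the current graph until there is none, or until one vertex is left.
The resulting {\em pruned subgraph} is unique up to isomorphism~\cite{DP18}.

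\subsection*{Maximum Matching}

A vertex is {\em exposed} by a matching if no edge of the matching contains it.
Let $\odd(H)$ be the number of components of odd order in a graph $H$.
By Tutte's theorem~\cite{Tut47}, $H$ has a perfect matching if and only if $\odd(H-S)\le|S|$ for every $S\subseteq V(H)$.
The following problem, from~\cite{CDP19}, arises at each node of the modular decomposition.

\begin{center}
\fbox{\begin{minipage}{.95\linewidth}
\begin{problem}[\textsc{Module Matching}]\
\begin{description}
\item[Input:] A graph $G'$ on vertices $1,\dots,p$; graphs $H_1,\dots,H_p$, and a maximum matching $F_i$ of each $H_i$.
\item[Output:] A maximum matching of the graph obtained from $G'$ by substituting $H_i$ for $i$, for every $i$.
\end{description}
\end{problem}
\end{minipage}}
\end{center}

We write $n'$ for the order of the substituted graph, and $m'$ for its number of edges between distinct modules.
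If $G'$ is connected and $p\ge2$, then $n'\le2m'$.
The edges of $H_i$ outside $F_i$ can be ignored~\cite{CDP19}.
The reduction rules of Ducoffe and Popa, applied along a pruning sequence, give the following.

\begin{theorem}[{\cite[Section 4]{DP18}}]\label{thm:rules}
Consider an instance of {\sc Module Matching} with $G'$ connected and $p\ge2$, together with a pruning sequence of $G'$.
In $\Oh(p+m')$ time it can be reduced to an instance whose quotient is isomorphic to an induced subgraph of the pruned subgraph of $G'$, whose modules have maximum degree at most one, and for which $n'$ and $m'$ are no larger.
A solution of the new instance can be turned into a solution of the old one within the same time.
\end{theorem}

\begin{theorem}[\cite{KN18}]\label{thm:kn}
{\sc Module Matching} can be solved in $\Oh(p^3\log p+n')$ time.
\end{theorem}

The latter is the step that Kratsch and Nelles perform at each node.
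They replace $H_i$ by three vertices of capacities $|F_i|$, $|F_i|$ and $|V(H_i)|-2|F_i|$, the first two being adjacent, and they call Gabow's $b$-matching algorithm~\cite{Gab18}.

\paragraph{Data structures.}
We use standard partition refinement: splitting every set of a partition according to membership in a set $X$ takes $\Oh(1+|X|)$ time.
We also use {\em tabulation}.
Suppose that a subproblem is described by a word whose length and alphabet are bounded by a computable function of our parameters.
Then we solve all possible such subproblems beforehand, by exhaustive search, and we store the answers in a trie where each node has an array of children.
The time for this depends only on the parameters, and we always assume that $n$ exceeds it.
Afterwards, an answer is reached in time proportional to the length of its word.

\section{A decomposition into well-linked sets}\label{sec:decomposition}

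In this section $k\ge1$, and $G$ has rank-width at most $k$ unless stated otherwise.
We set $c=3\cdot4^k$ and $q=2^{6k}$.

\subsection{Well-linked sets}

\begin{definition}
A bipartition $(Y_1,Y_2)$ of $Y\subseteq V$ is {\em reducing} if $\rho(Y_1)<\rho(Y)$ and $\rho(Y_2)<\rho(Y)$.
A set is {\em well-linked} if it has no reducing bipartition.
\end{definition}

Singletons and sets of cut-rank zero are well-linked.
In the next two lemmas, ${\cal P}$ is a partition of $V$ into well-linked parts, and $Y$ is a nonempty union of parts.

\begin{lemma}\label{lem:uncross}
If $Y$ is not well-linked, then it has a reducing bipartition into two unions of parts.
\end{lemma}

\begin{proof}
Take a reducing bipartition $(Y_1,Y_2)$ that divides as few parts as possible, and suppose that it divides a part $X$.
Since $X$ is well-linked, we may assume that $\rho(X\cap Y_1)\ge\rho(X)$.
Then $\rho(Y_1\cup X)\le\rho(Y_1)$ by~\eqref{eq:sub}.
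Since $X\setminus Y_2=X\cap Y_1$, we also have $\rho(Y_2\setminus X)\le\rho(Y_2)$ by~\eqref{eq:pos}.
So $(Y_1\cup X,Y_2\setminus X)$ is reducing and it divides fewer parts, a contradiction.
\end{proof}

\begin{lemma}\label{lem:linked}
The following hold.
\begin{enumerate}
\item\label{it:rank} Every well-linked set has cut-rank at most $3k$.
\item\label{it:layout} If $\rho(Y)\le6k$, then the parts contained in $Y$ have a layout of width at most $6k$. In particular, ${\cal P}$ has such a layout.
\item\label{it:few} $Y$ can be partitioned into at most $2^{12k+1}(1+\rho(Y))$ well-linked unions of parts.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X\subseteq V$, let $B_X\subseteq V\setminus X$ index a column basis of $A[X,V\setminus X]$.
For every $W\subseteq V$ we have $\rho(X\cup W)\ge\rk A[X,B_X\setminus W]=|B_X\setminus W|$.
Hence, by~\eqref{eq:sub},
\begin{equation}\label{eq:basis}
\rho(X\cap W)\le\rho(X)+\rho(W)-|B_X\setminus W|.
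\end{equation}

(\ref{it:rank}) Suppose that $|B_X|=\rho(X)\ge3k+1$.
In a layout of $G$ of width at most $k$, let $t$ be a lowest node with $|V_t\cap B_X|\ge k+1$.
It is not a leaf, so $|V_t\cap B_X|\le2k$ and $|B_X\setminus V_t|\ge k+1$.
By~\eqref{eq:basis}, applied to $W=V_t$ and to $W=V\setminus V_t$, the bipartition $(X\cap V_t,X\setminus V_t)$ is reducing.

(\ref{it:layout}) We use induction on the number of parts in $Y$, and we may assume that there are at least two.
If $\rho(Y)\le3k$, then take any part $X\subseteq Y$.
By Item~\ref{it:rank} and~\eqref{eq:pos}, both $X$ and $Y\setminus X$ have cut-rank at most $6k$.
If $\rho(Y)>3k$, then $Y$ is not well-linked, and we take the bipartition of Lemma~\ref{lem:uncross}.
In both cases we join layouts of the two sides under a new root.

(\ref{it:few}) By Lemma~\ref{lem:uncross} and induction on $j$, a union of parts of cut-rank at most $j$ can be partitioned into at most $2^j$ well-linked unions of parts.
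So we may assume that $\rho(Y)>0$.
Apply Lemma~\ref{lem:cut} to a layout of ${\cal P}$ of width at most $6k$, where ${\cal B}$ is the set of parts that meet $B_Y$.
We get at most $2\rho(Y)$ disjoint unions of parts that cover $Y$, avoid $B_Y$ and have cut-rank at most $12k$.
For each such set $W$, inequality~\eqref{eq:basis} gives $\rho(Y\cap W)\le12k$.
It remains to partition each set $Y\cap W$ into at most $2^{12k}$ well-linked unions of parts.
\end{proof}

By Item~\ref{it:layout}, merging parts into well-linked sets never leads to a dead end.
By Item~\ref{it:few}, the number of parts drops a lot if we can cover most of them by small sets whose cut-ranks have a small sum.
The next two subroutines serve to find such sets.

\subsection{Two subroutines}

Let $L\subseteq R\subseteq V$ and $S\subseteq R$.
The vertices of $L$ with a given trace on $S$ form a {\em cell}.
Let ${\cal C}$ be the set of nonempty cells, and let $C(u)$ be the cell of $u$.
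For $y\in R$, set $\maj(C,y)=1$ if $|C\cap N(y)|>|C|/2$, and $\maj(C,y)=0$ otherwise.
The {\em difference matrix} is the matrix over $\mathrm{GF}(2)$ defined by
\[
D[u,y]=A[u,y]+\maj(C(u),y)\qquad(u\in L,\ y\in R).
\]

\begin{lemma}\label{lem:cells}
Given $L\subseteq R$ and $\tau\ge1$, we can compute in $\Oh(|R|+\vol(L))$ time a set $S\subseteq R$, its cells, and the nonzero entries of $D$, such that $|{\cal C}|\le1+4c^2|R|/\tau$ and every column of $D$ has at most $\tau$ nonzero entries.
\end{lemma}

\begin{proof}
We obtain the lists $N(y)\cap L$, for $y\in R$, by scanning the adjacency lists of $L$.
Start with $S=\emptyset$, and consider each $y\in R$ once.
With respect to the current cells, compute
\[
\cost(y)=\sum_{C}\min\{|C\cap N(y)|,\,|C\setminus N(y)|\}.
\]
If $\cost(y)>\tau$, then add $y$ to $S$ and split the cells accordingly.
This takes $\Oh(1+|N(y)\cap L|)$ time.
Splitting cells never increases a cost, and the vertices of $S$ get cost zero.
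So all final costs are at most $\tau$.
The final cost of $y$ is the number of nonzero entries in its column.
We list these entries by scanning $C$ if $\maj(C,y)=1$, and $C\cap N(y)$ otherwise, again in $\Oh(1+|N(y)\cap L|)$ time.

It remains to bound $|{\cal C}|$, and we may assume that $S\ne\emptyset$.
By Lemma~\ref{lem:traces}, $|{\cal C}|\le c|S|$, so fewer than $c|S|$ splits occur.
Hence at least half of the vertices of $S$ split at most $2c$ cells each.
Call a set large if it has more than $\tau/(2c)$ vertices.
Each of these vertices of $S$ had cost greater than $\tau$, so it split some cell into two large sets.
Consider the binary tree of all the splits, and its subtree formed by the large sets.
The leaves of this subtree are pairwise disjoint, so it has fewer than $2c|R|/\tau$ nodes with two children.
Therefore $|S|\le4c|R|/\tau$, and $|{\cal C}|\le4c^2|R|/\tau$.
\end{proof}

The second subroutine cuts a graph of bounded treewidth into small pieces.
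Before calling Bodlaender's algorithm we shrink the graph by contractions and by merging twins, much as that algorithm does itself, so that the constant in the running time is absolute.

\begin{lemma}\label{lem:pieces}
For all integers $w,d\ge1$ we can compute an integer $s$ with the following property.
Given a graph $\Gamma$ of treewidth at most $w$ with $\nu\ge s$ vertices, we can find in $\Oh(\nu+|E(\Gamma)|)$ time disjoint sets $W_1,\dots,W_p\subseteq V(\Gamma)$, each of size at most $s$, such that
\[
\Big|V(\Gamma)\setminus\bigcup_iW_i\Big|+\sum_i\big(1+|N_\Gamma(W_i)|\big)\le\nu/d.
\]
\end{lemma}

\begin{proof}
By~\cite{Bod96}, there is a computable integer $\theta=\theta(w)\geq1$ such that, for any graph with $\nu'$ vertices and at most $w\nu'$ edges, $\theta\nu'$ steps suffice to find a tree decomposition of width at most $w$ or to report that there is none.
We may require its tree to be rooted, with at most two children per node.
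Set
\[
\Delta=4^{w+3}w\theta,\qquad\ell=13(w+1)\Delta\theta d,\qquad s=2\ell(w+1)\Delta\theta .
\]
Let $Z$ be the set of vertices of degree greater than $\Delta$.
As $|E(\Gamma)|\le w\nu$, we have $4^{w+2}|Z|\le\nu/(2\theta)$.
We partition $V(\Gamma)$ into {\em clusters} of at most $\Delta\theta$ vertices, in linear time.
\begin{itemize}
\item Every vertex of $Z$ is a cluster.
\item In each component of $\Gamma-Z$ with at least $\theta$ vertices, take a rooted spanning tree, and repeatedly cut off a minimal rooted subtree with at least $\theta$ vertices.
Each of these subtrees is a cluster, and so is the remainder if it is nonempty.
\item Group the other components of $\Gamma-Z$ by their neighbourhoods in $Z$, using partition refinement.
In each group, greedily pack the components into clusters of size less than $2\theta$, all but one of which have size at least $\theta$.
\end{itemize}
Contracting the components of $\Gamma-Z$ gives a graph of treewidth at most $w$, so of rank-width at most $w+1$.
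By Lemma~\ref{lem:traces} there are at most $3\cdot4^{w+1}(|Z|+1)$ groups.
Hence the number of clusters is at most $2\nu/\theta+4^{w+2}(|Z|+1)\le3\nu/\theta$.

Let $\Gamma'$ be the graph on the clusters, where two clusters are adjacent if an edge of $\Gamma$ joins them.
It is isomorphic to a minor of $\Gamma$: keep only one component in each packed cluster, then contract every cluster.
So we get a tree decomposition of $\Gamma'$ of width at most $w$ in at most $3\nu$ steps.
In particular, its total size is at most $3\nu$.

By cutting off minimal subtrees with at least $\ell$ nodes, we delete at most $3\nu/\ell$ edges of its tree so that each of the $p\le4\nu/\ell$ remaining subtrees has at most $2\ell$ nodes.
The {\em adhesion} of a deleted edge is the intersection of its two bags.
Let $W_i$ be the union of the clusters that appear in the $i$th subtree and in no adhesion.
These sets are disjoint, and $|W_i|\le s$.
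Every uncovered vertex is in a cluster of some adhesion.
Every neighbour of $W_i$ is in a cluster of the adhesion of a deleted edge incident to the $i$th subtree.
So the quantity to be bounded is at most $3(w+1)\Delta\theta\cdot3\nu/\ell+4\nu/\ell\le\nu/d$.
\end{proof}

\subsection{One round of contractions}\label{sec:round}

Fix an integer $\lambda\ge2^{18k+4}$, and set $\tau=4c^2\lambda^2$ and $w=17q^3\tau$.
Let $s$ be given by Lemma~\ref{lem:pieces} for $w$ and $d=\lambda^2$.
We sort the vertices once and for all as $v_1,\dots,v_n$, by nonincreasing degree.

We maintain a partition ${\cal P}$ of $V$ into well-linked parts, which are initially the singletons.
For each part we keep an ordered list of {\em representatives}, one in each of its classes.
By Lemma~\ref{lem:linked}, a part has at most $8^k$ representatives.
Let $R$ be the set of all representatives, and $r=|R|$.
If $Y$ is a union of parts, then every row of $A[Y,V\setminus Y]$ equals a row indexed by $R\cap Y$, and every column equals a column indexed by $R\setminus Y$.
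Thus:
\begin{equation}\label{eq:reps}
\text{$\rho(Y)$ and the classes of $Y$ are determined by $A[R\cap Y,R\setminus Y]$.}
\end{equation}
A part is {\em high} if it has a representative $v_j$ with $j\le r/\lambda^2$, and {\em low} otherwise.
There are at most $r/\lambda^2$ high parts.
Let $L$ be the set of representatives of the low parts.
A round only reads the adjacency lists of $L$.
It is performed if $r\ge r_0=8^ks+\lambda^2$, and it has three phases.

\paragraph{First phase: sparsification.}
We apply Lemma~\ref{lem:cells} to $L$, $R$ and $\tau$, so that $|{\cal C}|\le2r/\lambda^2$.
Then we build a graph $\Gamma$ with vertex set ${\cal P}\cup{\cal C}$.
A part is adjacent to the cells that meet it.
Two distinct parts are adjacent if $D[u,y]=1$ for a representative $u$ of one and a representative $y$ of the other.
Note that $s\le|V(\Gamma)|\le2r$.

\begin{claim}\label{claim:tw}
$\Gamma$ has treewidth at most $w$.
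\end{claim}

\begin{proofclaim}
Let $T$ be a layout of ${\cal P}$ of width at most $6k$ (Lemma~\ref{lem:linked}).
An edge of $T$ defines a bipartition $(U,U')$ of $V$, where each side has at most $q$ classes.
Call a cell {\em crossing} if it meets both sides.
Its trace on $S\cap U'$ is that of a vertex of $U$, and its trace on $S\cap U$ is that of a vertex of $U'$.
So there are at most $q^2$ crossing cells.

We count the nonzero rows of $D[L\cap U,R\cap U']$.
First keep only the rows whose cell is contained in $U$.
In this submatrix, column $y$ depends only on $N(y)\cap U$.
So there are at most $q$ distinct columns, each with at most $\tau$ nonzero entries, and at most $q\tau$ nonzero rows.
Next, a row $u$ in a crossing cell depends only on $C(u)$ and on the class of $u$ in $U$.
So there are at most $q^3$ distinct such rows, and each nonzero one occurs at most $\tau$ times.
In total, at most $2q^3\tau$ rows are nonzero.
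The same holds with $U$ and $U'$ exchanged.

For a cell $C$, let $T_C$ be the smallest subtree of $T$ containing the parts that meet $C$.
For a part $X$, let $T_X$ be the smallest subtree containing $X$ and the parts of all $y$ such that $D[u,y]=1$ for some $u\in X\cap L$.
Adjacent vertices of $\Gamma$ have intersecting subtrees, so these subtrees define a tree decomposition of $\Gamma$.
By the above, an edge of $T$ lies in at most $4q^3\tau+q^2$ subtrees.
The subtrees without an edge are leaves, with at most $1+8^k$ of them at each leaf.
Hence every bag has size at most $3(4q^3\tau+q^2)+1+8^k\le w$.
\end{proofclaim}

\paragraph{Second phase: grouping.}
We apply Lemma~\ref{lem:pieces} to $\Gamma$, and we obtain $W_1,\dots,W_p$.
Let $Y_i$ be the union of the low parts that belong to $W_i$.

\begin{claim}\label{claim:sum}
$\sum_i(1+\rho(Y_i))\le5\cdot8^k\,r/\lambda^2$.
\end{claim}

\begin{proofclaim}
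The matrix $A[R\cap Y_i,R\setminus Y_i]$ is the sum of $D[R\cap Y_i,R\setminus Y_i]$ and of a matrix whose row $u$ depends only on $C(u)$.
A nonzero column of the former is indexed by a representative of a part in $N_\Gamma(W_i)$, or of one of the $h_i$ high parts in $W_i$.
Every cell that meets $Y_i$ is in $W_i\cup N_\Gamma(W_i)$.
So, by~\eqref{eq:reps},
\[
\rho(Y_i)\le8^k\big(|N_\Gamma(W_i)|+h_i\big)+|{\cal C}\cap W_i| .
\]
We conclude from $\sum_i(1+|N_\Gamma(W_i)|)\le2r/\lambda^2$, $\sum_ih_i\le r/\lambda^2$ and $|{\cal C}|\le2r/\lambda^2$.
\end{proofclaim}

\paragraph{Third phase: contraction.}
We partition each nonempty $Y_i$ into as few well-linked unions of parts as possible.
These sets become parts, and the old parts outside $\bigcup_iY_i$ are kept.
For each new part, we choose its representatives among the old ones.
We also record a layout of width at most $6k$ of the old parts that it contains, which exists by Lemma~\ref{lem:linked}.

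\begin{claim}\label{claim:shrink}
After the round there are at most $r/\lambda$ representatives.
\end{claim}

\begin{proofclaim}
A kept part is high or it lies in no $W_i$, so at most $3r/\lambda^2$ parts are kept.
By Lemma~\ref{lem:linked} and Claim~\ref{claim:sum}, at most $10\cdot2^{15k}r/\lambda^2$ parts are created.
So there are at most $2^{15k+4}r/\lambda^2$ parts, and at most $2^{18k+4}r/\lambda^2\le r/\lambda$ representatives.
\end{proofclaim}

\paragraph{Complexity analysis.}
The first two phases take $\Oh(r+\vol(L))$ time, which also bounds the size of $\Gamma$.
For the third phase, let $Y=Y_i$.
Its {\em local matrix} consists of $A[R\cap Y,R\cap Y]$ and of one copy of each distinct nonzero column of $A[R\cap Y,R\setminus Y]$.
We compute it, in sparse form, by partition refinement on the neighbours of $R\cap Y$.
We write it row by row, and part by part, as a word of length $\Oh(|R\cap Y|+\vol(R\cap Y))$.
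As there are at most $8^ks$ rows, the length and the alphabet are also bounded in terms of $k$ and $\lambda$.

By~\eqref{eq:reps}, this word determines the cut-rank and the classes of every union of parts inside $Y$.
By Lemma~\ref{lem:uncross}, it also determines which of these unions are well-linked.
So we can tabulate the new parts, their classes, their representatives and their annotated layouts, all in terms of row numbers.
Copying the answer without the annotations takes $\Oh(|R\cap Y|)$ time.
Overall, a round takes $\Oh(r+\vol(L))$ time.

\subsection{The decomposition algorithm}

We now drop the assumption on the rank-width of $G$.

\begin{theorem}\label{thm:decomposition}
For $k\ge1$ and $\lambda\ge2^{18k+4}$ we can compute an integer $n_0$ with the following property.
Given a graph $G$ with $n\ge n_0$ vertices, in $\Oh(n+m)$ time we can either report correctly that its rank-width exceeds $k$, or output:
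\begin{enumerate}
\item a layout of $G$ of width at most $6k$; and
\item a partition ${\cal P}_1$ of $V$ into at most $n/\lambda$ parts of size at most $n_0$, the classes of these parts, and an annotated layout of ${\cal P}_1$ of width at most $6k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that the rank-width is at most $k$.
We perform rounds as long as $r\ge r_0$.
Then we compute $A[R,R]$ in $\Oh(n+m)$ time, and we find an annotated layout of the last partition, of width at most $6k$, by exhaustive search.
We take $n_0\ge r_0$ larger than the time for this search and for the tabulation.
Gluing all the recorded layouts gives the first output.

Let ${\cal P}_1$ be the partition after the first round.
In this round all vertices are representatives, so the table gives us the classes of the new parts.
The layouts recorded after this round form a layout of ${\cal P}_1$, where we number the classes of a part in the order of its representatives.
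This layout has fewer than $n/\lambda$ internal nodes.
Copying their annotations takes $\Oh(q^2n/\lambda)=\Oh(n)$ time.

Let $r_i$ and $L_i$ be the values of $r$ and $L$ in round $i\geq1$.
By Claim~\ref{claim:shrink} we have $r_{i+1}\le r_i/\lambda$, and so $\sum_ir_i=\Oh(n)$.
We now bound $\sum_i\vol(L_i)$.
Every $v_j\in L_i$ satisfies $j>r_i/\lambda^2$.
For a given $j$, the condition $r_i/\lambda^2<j\le r_i$ holds in at most two rounds.
So the vertices with $j\le r_i$ contribute at most $4m$ in total.
The other vertices of $L_i$ contribute at most
\[
r_i\deg(v_{r_i})\le2\sum_{r_i/2<j\le r_i}\deg(v_j).
\]
These ranges of indices are disjoint for distinct rounds, so their total contribution is also at most $4m$.
Hence the running time is $\Oh(n+m)$.

On an arbitrary graph we run the same algorithm, and we check the bounds proved above as we go: on the number of cells, of edges of $\Gamma$ and of clusters, on the treewidth of $\Gamma'$, on the cut-ranks and the widths, and on the number of representatives.
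If a check fails, then the rank-width exceeds $k$.
If none fails, then the time analysis applies, and the output is correct because all cut-ranks and classes were computed exactly.
\end{proof}

\section{Computing the matching}\label{sec:matching}

A matching can send an unbounded number of edges across a cut of small rank.
We show that the possible numbers still have a description of bounded size.
Then we use this description along a layout, and finally we combine the resulting algorithm with pruning.

\subsection{Exposure vectors}

Let $H$ be a graph whose vertex set is partitioned into $K_1,\dots,K_q$, some of them possibly empty.
Let $J\subseteq\mathbb N^q$ be the set of vectors $e$ such that some matching of $H$ exposes exactly $e_i$ vertices of $K_i$, for every $i$.
The {\em pattern} of $e\in\mathbb N^q$ is the vector $\pi\in\{0,1,2\}^q$ where $\pi_i$ is $0$, $1$ or $2$ according to whether $e_i$ is zero, odd, or even and positive.
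The {\em profile} of $H$ is the table of the $9^q$ values
\[
\beta(\pi,a)=\max\{\langle a,e\rangle: e\in J\text{ has pattern }\pi\},\qquad\pi\in\{0,1,2\}^q,\ a\in\{-1,0,1\}^q,
\]
where $\max\emptyset=-\infty$.

\begin{lemma}\label{lem:profile}
A vector $e\in\mathbb N^q$ with pattern $\pi$ belongs to $J$ if and only if $\langle a,e\rangle\le\beta(\pi,a)$ for every $a\in\{-1,0,1\}^q$.
\end{lemma}

\begin{proof}
The condition is clearly necessary.
Let $H_e$ be obtained from $H$ by adding, for every $i$, a set $I_i$ of $e_i$ new vertices whose neighbourhood is $K_i$.
Then $e\in J$ if and only if $H_e$ has a perfect matching.

Suppose that $e\notin J$, and let $S$ be an inclusion-wise minimal set with $\odd(H_e-S)>|S|$.
Each $I_i$ is contained in $S$ or disjoint from $S$.
Indeed, let $x\in I_i\cap S$ and $x'\in I_i\setminus S$.
All neighbours of $x$ outside $S$ lie in the component of $x'$.
So removing $x$ from $S$ decreases the number of odd components by at most one, which contradicts minimality.

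Set $a_i=-1$ if $\emptyset\ne I_i\subseteq S$.
Set $a_i=1$ if $I_i\neq\emptyset$, $I_i\cap S=\emptyset$ and $K_i\subseteq S$.
Set $a_i=0$ otherwise.
For any vector $e'$ with pattern $\pi$, let $S'\subseteq V(H_{e'})$ consist of $S\cap V(H)$ and of the new vertices of the indices $i$ with $a_i=-1$.
In $H_{e'}-S'$, the new vertices of the indices with $a_i=1$ are isolated.
Every other component meets $V(H)$.
The partition of $V(H)\setminus S$ into these components, and their parities, depend only on $\pi$.
Hence
\[
\odd(H_{e'}-S')-|S'|=\gamma+\langle a,e'\rangle
\]
for a number $\gamma$ that does not depend on $e'$.
This quantity is positive for $e'=e$.
By Tutte's theorem, it is at most zero whenever $e'\in J$.
Therefore $\langle a,e\rangle>\beta(\pi,a)$.
\end{proof}

\subsection{Dynamic programming}\label{sec:dp}

Consider an annotated layout of width at most $6k$ of a partition of $V$, and let $q=2^{6k}$.
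For a node $t$, let $J_t$ be the set $J$ of the graph $G[V_t]$, partitioned into the classes of $V_t$ and padded with empty sets.

Let $t_1,t_2$ be the children of $t$.
A matching of $G[V_t]$ consists of a matching of $G[V_{t_1}]$, a matching of $G[V_{t_2}]$, and some number $y_{ij}$ of edges between the $i$th class of $V_{t_1}$ and the $j$th class of $V_{t_2}$, for all $i,j$.
So $e\in J_t$ if and only if there are $e^1\in J_{t_1}$, $e^2\in J_{t_2}$, $g^1,g^2\in\mathbb N^q$ and $y\in\mathbb N^{q\times q}$ such that
\begin{equation}\label{eq:join}
e^1_i=g^1_i+\sum_jy_{ij},\qquad e^2_j=g^2_j+\sum_iy_{ij},\qquad e_l=\sum_{i\to l}g^1_i+\sum_{j\to l}g^2_j,
\end{equation}
and $y_{ij}=0$ whenever no edge joins the two classes.
Here $i\to l$ and $j\to l$ mean that the class of the child is contained in the $l$th class of $V_t$.
The converse direction holds because adjacent classes are joined by all possible edges, so it does not matter which of their vertices are exposed.

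\begin{lemma}\label{lem:node}
There is a computable function $h$ such that, given the profiles of $t_1$ and $t_2$, each of the following tasks takes at most $h(q)$ arithmetic operations: computing the profile of $t$; and finding a solution of~\eqref{eq:join} for a given $e\in J_t$.
\end{lemma}

\begin{proof}
We try all patterns for $e$, $e^1$ and $e^2$, and we skip those for which a child has profile $-\infty$.
A coordinate $x$ has pattern $0$ if $x=0$, and it has pattern $\pi_i\in\{1,2\}$ if $x=2z+\pi_i$ for an integer $z\ge0$.
By Lemma~\ref{lem:profile}, the conditions $e^1\in J_{t_1}$ and $e^2\in J_{t_2}$ are now linear inequalities.
So both tasks reduce to a bounded number of integer programs with $\Oh(q^2)$ variables.
Their polyhedra are bounded.
Their matrices and objectives belong to a finite family that depends only on $q$; the input only affects the right-hand sides.

We solve the linear relaxation of each program by enumerating its vertices.
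Then we use the proximity theorem of Cook, Gerards, Schrijver and Tardos~\cite{CGST86}.
It states that if an integer program with $d$ variables has an optimal solution, and if all subdeterminants of its integer matrix are at most $\delta$ in absolute value, then every optimal solution of the relaxation is within $\ell_\infty$-distance $d\delta$ of an optimal integer solution.
We try all the integer points within this distance.
The number of operations depends only on $q$.
\end{proof}

All numerators and denominators in this computation are at most $n$ times a function of $q$.
So they fit in $\Oh(1)$ words when $n$ is large enough.

\begin{theorem}\label{thm:rw}
For every $k\ge1$ we can compute an integer $n_1(k)$ such that, given a graph with $n\ge n_1(k)$ vertices, in $\Oh(n+m)$ time we can either output a maximum matching or report correctly that the rank-width exceeds $k$.
\end{theorem}

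\begin{proof}
We apply Theorem~\ref{thm:decomposition} with $\lambda=\max\{2^{18k+4},h(q)\}$, and we work on the annotated layout of ${\cal P}_1$.
Its leaves are handled by tabulation.
For $X\in{\cal P}_1$, we describe $G[X]$ and the classes of $X$ by a word of length $\Oh(|X|+\vol(X))$.
Since $|X|\le n_0$, the table can store the profile of $G[X]$ and one matching for each vector of its set $J$.
We choose $n_1(k)$ large enough for this.
Then we make three passes over the layout.

First, we compute all the profiles bottom-up, using Lemma~\ref{lem:node}.
The set $V$ has a single class.
So the profile of the root gives the least number of exposed vertices in a matching of $G$, and we assign the corresponding vector to the root.

Second, we go top-down.
At a node with vector $e$ we solve~\eqref{eq:join}, we store $y$, and we assign $e^1$ and $e^2$ to the children.

Third, we build the matching bottom-up, keeping a list of the exposed vertices of each class.
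At a leaf we copy from the table a matching that realizes the assigned vector.
At an internal node, for all $i,j$, we remove $y_{ij}$ vertices from each of the two corresponding lists and we match them in pairs.
Then we concatenate the lists according to the annotation.
By induction, the matching of $G[V_t]$ realizes the vector assigned to $t$.
So the final matching is maximum.

We spend $\Oh(1)$ time per vertex, $\Oh(n+m)$ time on the words, and $\Oh(h(q)+q^2)=\Oh(\lambda)$ time at each of the at most $2n/\lambda$ nodes.
\end{proof}

\subsection{Pruning}

The factor $\log n$ in~\cite{DP18} comes from the detection of twins, which uses the trie of Lanlignel, Raynaud and Thierry~\cite{LRT00}.
We remove it by accessing the children of a node directly.

\begin{proposition}\label{prop:pruning}
A pruning sequence of a graph can be computed in $\Oh(n+m)$ time.
\end{proposition}

\begin{proof}
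We keep the vertices in buckets according to their current degree, in $\Oh(n+m)$ total time.
This detects all the one-vertex extensions other than twins.
For twins we keep a trie of the sorted open neighbourhoods, and another one of the sorted closed neighbourhoods.
We describe the first, the second being handled in the same way.

A node stores its letter, its parent, its children, and the vertices whose word ends there.
We link together the nodes with the same letter.
We also link together the nodes that store at least two vertices, which are exactly the places where twins appear.
An array indexed by pairs (node, letter) gives the child with a given letter in constant time.
This array needs no initialization~\cite[Exercise 2.12]{AHU74}.
Initially the trie has $\Oh(n+m)$ nodes, and no node is created afterwards.

To delete a vertex $y$, we first remove its own word, and we destroy the nodes that no longer lead to any word.
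Then, for each node $a$ with letter $y$, we detach $a$ from its parent $b$ and we call {\sc Merge}$(a,b)$.
This procedure moves the vertices stored at $a$ to $b$.
Then it considers each child $a'$ of $a$.
If $b$ has a child $b'$ with the same letter, then it calls {\sc Merge}$(a',b')$, and otherwise it makes $a'$ a child of $b$.
Finally it destroys $a$.
The effect is to erase the letter $y$ from all the words.

Each call destroys a node, so there are $\Oh(n+m)$ calls over all deletions.
The remaining work consists in moving vertices and reattaching subtrees.
During the deletion of $y$, these vertices and subtrees account for disjoint nonempty sets of words that contained $y$.
So there are $\Oh(1+\deg(y))$ of them.
\end{proof}

The array in this proof has polynomially many cells, of which $\Oh(n+m)$ are touched.
Replacing it with a hash table gives linear space and expected linear time.
Theorems~\ref{thm:decomposition} and~\ref{thm:rw} do not use this array.

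\subsection{Main result}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $G$ be a graph, and consider the pruned subgraphs of the prime quotient subgraphs in its modular decomposition.
\begin{enumerate}
\item If they all have clique-width at most $k$, then a maximum matching of $G$ can be computed in $\Oh(n+m)+f(k)$ time, for a computable function $f$.
\item If they all have order at most $k$, where $k\ge2$, then a maximum matching of $G$ can be computed in $\Oh(k^2\log k\cdot n+m)$ time.
\end{enumerate}
Both algorithms are deterministic, and their only input is $G$.
\end{theorem}

\begin{proof}
We compute the modular decomposition, and we solve {\sc Module Matching} at its nodes bottom-up.
Over all the nodes, the values $p$ sum to $\Oh(n)$ and the values $m'$ sum to $m$.
If the quotient is edgeless, then the union of the matchings $F_i$ is a solution.
Otherwise we apply Proposition~\ref{prop:pruning} and Theorem~\ref{thm:rules}, in $\Oh(p+m')$ time.
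A complete quotient is pruned to a single vertex, and then the reduced instance is trivial.
It remains to solve the reduced instances at the prime nodes.

For the second item we use Theorem~\ref{thm:kn}.
The reduced quotient has at most $\min\{k,p\}$ vertices, so the node costs $\Oh(k^2\log k\cdot p+m')$ time.

For the first item, assume for now that we know $k$.
We build the substituted graph $G^*$ of the reduced instance, which has $\Oh(m')$ vertices and edges.
Its rank-width is at most $k$.
Indeed, take a layout of the quotient of width at most $k$.
Replace each leaf by a layout of its module in which every node corresponds to a single vertex or to a union of components of the module.
The new nodes have cut-rank at most one, and the cut-ranks of the old nodes are unchanged.
If $G^*$ has at least $n_1(k)$ vertices, then we apply Theorem~\ref{thm:rw}.
Otherwise we read a maximum matching of $G^*$ in a table, which is shared by all the nodes.
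Both cases take $\Oh(m')$ time.
So there is a computable threshold $n_2(k)$ such that, if $n\ge n_2(k)$, we obtain in $\Oh(n+m)$ time a maximum matching, or a correct report that the hypothesis fails for $k$.

Finally, we remove the need to know $k$.
Consider a program that, for $j=1,2,\dots$ in turn, computes $n_2(j)$ and counts up to it.
Let $f_0(j)$ be the number of steps after which it finishes stage $j$.
We run this program for $n$ steps.
Let $j$ be the last finished stage, if any, so that $n\ge n_2(j)$.
We run the above algorithm with parameter $j$.
If it fails, or if no stage was finished, then $n<f_0(k)$.
In this case we call the algorithm of~\cite{MV80}, whose running time is now bounded by a computable function of $k$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Graphs of bounded clique-width}

Pruned subgraphs of quotient subgraphs are isomorphic to induced subgraphs of $G$.
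Furthermore, bounded treewidth implies bounded clique-width~\cite{CR05}.
So Theorem~\ref{thm:main} has the following consequence.

\begin{corollary}
{\sc Maximum Matching} can be solved in $\Oh(n+m)+f(k)$ time on the graphs of clique-width at most $k$, and on the graphs whose prime quotient subgraphs have treewidth at most $k$, for a computable function $f$.
No decomposition is needed in the input.
\end{corollary}

The second case answers the question of~\cite{DP18} on modular treewidth with a linear bound.
The first case covers the graphs of bounded split-width, and it makes the bound of~\cite{Duc22} linear.

\paragraph{Capacities.}
Given $b:V\to\mathbb N$, a {\em $b$-matching} assigns a nonnegative integer to every edge so that the total at each vertex $v$ is at most $b(v)$.

\begin{proposition}
Given $k$ and a graph of clique-width at most $k$, a $b$-matching of maximum total value can be computed with $f(k)\cdot n+\Oh(m)$ arithmetic operations, for a computable function $f$.
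\end{proposition}

\begin{proof}
We compute a layout of $G$ by Theorem~\ref{thm:decomposition}, or by exhaustive search if $n<n_0$.
We copy the annotations of all its nodes, including those of the first round, in $\Oh(q^2n)$ time.
The $b$-matchings of $G$ correspond to the matchings of the graph in which each $v$ is replaced by $b(v)$ nonadjacent twins.
For this graph, the set $J$ of the leaf $v$ consists of the single vector $(b(v),0,\dots,0)$, and~\eqref{eq:join} is unchanged.
We make the three passes of Theorem~\ref{thm:rw}, with lists of vertices that carry their remaining capacities.
In the third pass, each step takes the first vertices of two lists and gives their edge as large a value as possible.
This exhausts a vertex or a number $y_{ij}$, so there are $\Oh(q^2n)$ steps.
\end{proof}

\paragraph{Other problems.}
An annotated layout of $G$ with at most $q$ classes per node yields a clique-width expression with $2q$ labels in $\Oh(q^2n)$ time.
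It suffices to use disjoint labels for the two children, to add the edges, and to relabel; see~\cite{Rao08}.
Hence the monadic second-order optimization problems of Courcelle, Makowsky and Rotics~\cite{CMR00} can be solved in linear time on every class of bounded clique-width, without being given an expression.

\subsection{Graphs of unbounded clique-width}

Pruning does enlarge the scope of Theorem~\ref{thm:main}; see~\cite{Rao08} for a study of the clique-width of graphs built by one-vertex extensions.
Here is an example.
For $j=1,\dots,\ell^2$, add a vertex $x_j$, which is isolated if $j\le\ell$ and pendant at $x_{j-\ell}$ otherwise, and then add a universal vertex $z_j$.
In every induced subgraph the most recent vertex is a one-vertex extension, so all the pruned subgraphs are trivial.
On the other hand, $x_i$ is adjacent to $z_j$ if and only if $i\le j$.
Colour the vertices $z_j$, and the vertices $x_j$ for which $\ell$ divides $j$.
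Then a fixed first-order formula defines the order of the $x_j$, and from it the $\ell\times\ell$ grid.
Such transductions preserve bounded clique-width~\cite{CE12}, so these graphs have unbounded clique-width.

\section{Open problems}\label{sec:open}

The main question that we leave open is the dependence on the parameter.
Can {\sc Maximum Matching} be solved in $k^{\Oh(1)}(n+m)$ time on graphs of clique-width $k$, even if an expression is given?
Our profiles have exponential size, so a different idea seems to be needed.
It would also be interesting to compute the exact rank-width within the time bound of Theorem~\ref{thm:decomposition}.

Finally, one may ask for linear time on the graphs of bounded twin-width.
This would have consequences for general graphs.
Indeed, subdividing every edge of an $n$-vertex graph at least $2\log n$ times gives a graph of twin-width at most four~\cite{BBD22}.
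If every edge receives an even number of new vertices, then a maximum matching of the subdivision yields one of the original graph.
So linear time for twin-width four would give an $\Oh((n+m)\log n)$-time algorithm for all graphs.

\end{document}
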